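\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{enumerate,booktabs}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\s}[1]{\mathsf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Img}{Im}

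\begin{document}

\title{Polar actions on compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C30; Secondary 53C35, 57S15}

\begin{abstract}
We prove that the orbits of a polar action on a compact simply connected Riemannian homogeneous space are lifted, through a homogeneous fibration, from a product of a trivial action, cohomogeneity one actions, Hermann actions, and polar actions on rank one symmetric spaces. The dimension and the invariant metric are arbitrary. In particular, an isotropy irreducible space of this kind with a nontrivial polar action of cohomogeneity at least two is symmetric.
\end{abstract}

\keywords{Polar action, homogeneous space, Hermann action, rank one symmetric space, homogeneous fibration}

\maketitle

\section{Introduction}\label{sec:intro}

Let a compact connected Lie group $H$ act by isometries on a complete Riemannian manifold $M$. The action is \emph{polar} if some complete connected immersed submanifold, called a \emph{section}, meets every orbit and does so orthogonally at each of its points. Sections are totally geodesic, and their dimension is the cohomogeneity of the action. If they are flat, the action is \emph{hyperpolar}. The basic hyperpolar examples are the cohomogeneity one actions and the \emph{Hermann actions}, in which a symmetric subgroup of the isometry group acts on a symmetric space of compact type.

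Polar actions on symmetric spaces of compact type are well understood. In rank one they were classified by Dadok~\cite{Dadok} and by Podest\`a and Thorbergsson~\cite{PoTh}, with an addition in~\cite{GK}. Kollross classified the hyperpolar actions on irreducible spaces~\cite{Ko02}, and proved that indecomposable hyperpolar actions of cohomogeneity at least two have the orbits of Hermann actions~\cite{Ko17}. Kollross and Lytchak~\cite{KoLy} showed that nontrivial polar actions on irreducible spaces of higher rank are hyperpolar. Finally, using buildings, Lytchak~\cite{Ly} and Kramer and Lytchak~\cite{KrLy} split an arbitrary polar action into trivial, hyperpolar and rank one factors.

Much less is known for homogeneous spaces that are not symmetric. Their invariant metrics come in large families, and there is no general description of their totally geodesic submanifolds. Dom\'inguez-V\'azquez, Ferreira and Otero~\cite{DFO} classified polar actions in dimension three, and noted that the general problem has hardly been studied. Gorodski, Kollross and Rodr\'iguez-V\'azquez~\cite{GKRV} proved that, on the real Stiefel manifolds of two-frames, the orbits of polar actions are lifted from the Grassmannian. Polar actions with a fixed point were considered in~\cite{KP,DiS,DDK}.

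In this article we show that lifting accounts for all polar actions on all compact simply connected homogeneous spaces. In the following statement one can always take $G$ to be the identity component of $\Isom(M)$.

\begin{customthm}{A}\label{th:A}
Let $G$ be a compact connected Lie group, and let $M=G/K$ be simply connected and endowed with any $G$-invariant Riemannian metric. Suppose that a closed connected subgroup $H$ of $G$ acts polarly on $M$. Then there are simply connected homogeneous $G$-spaces $N_0,\dots,N_r$ and a $G$-equivariant fibration
\[
\pi\colon M\longrightarrow N_0\times N_1\times\dots\times N_r
\]
such that the $H$-orbits in $M$ are precisely the sets $\pi^{-1}(H\cdot x_0\times\dots\times H\cdot x_r)$. The group $H$ acts trivially on $N_0$, which may be a point, and for each $i\geq1$ one of the following holds:
\begin{enumerate}[\rm(a)]
\item $H$ acts on $N_i$ with cohomogeneity one.
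\item $N_i$ is a symmetric space of compact type, on which $H$ has the orbits of a Hermann action.
\item $N_i$ is a compact symmetric space of rank one, on which $H$ acts polarly.
\end{enumerate}
The projections of $M$ onto $N_0$ and onto the factors of type {\rm(c)} are Riemannian submersions.
\end{customthm}

The actions in (b) and (c) are known by the results quoted above. Condition (a) does not involve the metric. For $N_i=G/L$ it says that $H\times L$ acts on $G$ with cohomogeneity one, and for simple $G$ such actions are classified in~\cite{Ko02}; we add nothing to that problem. Theorem~\ref{th:A} describes the orbit foliations that can occur. Whether a given lift is polar for a given metric is a further condition, discussed in Remark~\ref{rem:converse}.

Our second result concerns two situations in which there is no room for a fibration.

\begin{customthm}{B}\label{th:B}
In the setting of Theorem~\ref{th:A}, assume that $H$ acts nontrivially. Then $M$ is a Riemannian symmetric space in each of the following cases:
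\begin{enumerate}[\rm(i)]
\item The cohomogeneity is at least two, and $K$ is a maximal connected subgroup of $G$ (for instance, $M$ is isotropy irreducible).
\item $M$ is de Rham irreducible, and $H$ has a fixed point.
\end{enumerate}
\end{customthm}

Part (ii) was known for $H=K$ and $G$ semisimple~\cite{KP,DDK}, and when the section is a compact locally symmetric space~\cite{DiS}. For symmetric $M$, our arguments give a new proof of the theorem of Kollross and Lytchak, which uses neither buildings nor a case-by-case study of symmetric spaces of higher rank.

The idea of the proof is as follows. The universal cover of a section is a product of round spheres, Euclidean spaces and a factor without singular points. The main difficulty is to produce a rank one symmetric space from a spherical factor. We move the tangent vectors of that factor by all elements of $G$, obtaining a cone in each tangent space of $M$, and we prove that this cone has interior points in its linear span. The span is then the horizontal distribution of a Riemannian submersion onto a homogeneous space all of whose geodesics are closed.

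The paper is organized as follows. Section~\ref{sec:structure} collects facts on polar actions and determines the structure of the sections. In Section~\ref{sec:fibration} we attach a homogeneous fibration to each factor of a section. Euclidean factors are treated in Section~\ref{sec:flat} and spherical ones in Section~\ref{sec:sphere}. Theorems~\ref{th:A} and~\ref{th:B} are proved in Section~\ref{sec:proofs}.

\section{Polar actions and their sections}\label{sec:structure}

Throughout, $M=G/K$ and $H$ are as in Theorem~\ref{th:A}, and $o=eK$. Note that $K$ is connected. We fix an $\Ad(G)$-invariant inner product $Q$ on $\g{g}$, unrelated to the metric $\langle\cdot,\cdot\rangle$ of $M$. Orthogonality in $\g{g}$ refers to $Q$.

Let $X^*$ be the Killing field induced by $X\in\g{g}$. The \emph{moment} $\mu(v)\in\g{g}$ of a vector $v\in TM$ is defined by $Q(\mu(v),X)=\langle X^*,v\rangle$. The map $\mu$ is $G$-equivariant, is invariant under the geodesic flow, and sends $T_pM$ isomorphically onto $\g{g}_p^\perp$. A vector $v\in T_pM$ lies in the normal space $\nu_p$ of the orbit $H\cdot p$ if and only if $\mu(v)\perp\g{h}$. For Jacobi fields along a geodesic with moment $\xi$, the quantity $\omega(J_1,J_2)=\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$ is constant, and the Killing equation gives
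\begin{equation}\label{eq:omega}
\omega(X^*,Y^*)=-Q(X,[Y,\xi]),\qquad X,Y\in\g{g}.
\end{equation}
We write $\g{c}(\xi)$ for the centralizer of $\xi$ in $\g{h}$.

\subsection{Walls and slice representations}
For the following facts see \cite{PT}, \cite{Dadok}, \cite{AT} and \cite[\S2]{Ly}. Let $\Sigma$ be the universal cover of a section. We do not distinguish in the notation between points or vectors of $\Sigma$ and their images in $M$. Since $M$ is simply connected, $M/H=\Sigma/W$, where $W$ is a discrete group generated by reflections $s_\alpha$ in totally geodesic hypersurfaces $\alpha$, called \emph{walls}. The points outside the walls are the regular ones, and they have a common isotropy group $H_0$.

The points that lie on a wall $\alpha$ and on no other have a common isotropy group $H_\alpha$, which fixes $\alpha$ pointwise. At such a point $\nu_p=T_p\alpha\oplus U_\alpha$, and $H_\alpha$ is transitive on the unit sphere of $U_\alpha$. This sphere is $H_\alpha/H_0$ and has dimension $m_\alpha\geq 1$. The reflection $s_\alpha$ is induced by an element of the identity component $H_\alpha^0$. We regard $V_\alpha=\g{h}_\alpha/\g{h}_0$ as an $H_0$-module.

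At any $p\in\Sigma$, the slice representations of $H_p$ and $H_p^0$ on $\nu_p$ are polar, with section $T_p\Sigma$ and Weyl group $W_p$. They split according to the irreducible components of $W_p$, and
\begin{equation}\label{eq:slice}
\g{h}_p=\g{h}_0+\sum_{\alpha\ni p}\g{h}_\alpha,\qquad \dim\nu_p=\dim\Sigma+\sum_{\alpha\ni p}m_\alpha .
\end{equation}

\begin{lemma}\label{lem:rank2}
Let $\alpha\neq\beta$ be walls through a point $p$ such that $W_p$ is an irreducible reflection group of rank two.
\begin{enumerate}[\rm(i)]
\item If $\alpha$ and $\beta$ are not orthogonal, then $V_\alpha$ and $V_\beta$ have no irreducible summand in common.
\item If they are orthogonal, the elements of $H$ inducing $s_\beta$ fix every $H_0$-fixed vector of $V_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider the image of $H_p^0$ acting on the nontrivial summand of $\nu_p$. By \cite{Dadok,EH}, this is either the connected isotropy group of an irreducible symmetric space of rank two, or one of the orbit equivalent subgroups in Table~\ref{table:EH}.

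In the first case, $V_\alpha$ is the sum of the root spaces of the positive restricted roots vanishing on $\alpha$. For each root $\delta$, the central element of an associated $\s{SU}_2$ belongs to the principal isotropy group, and acts on the root space of $\varepsilon$ as $(-1)^{2\langle\varepsilon,\delta\rangle/\langle\delta,\delta\rangle}$. Given two roots that are neither proportional nor orthogonal, let $\delta$ be a longest one of the two. Then the two signs differ, which proves (i). Moreover, fixed vectors occur only in the root space of a longest root of $B_2$ or $BC_2$. The longest roots orthogonal to it are strongly orthogonal to it, so their $\s{SU}_2$'s act trivially on that root space. This proves (ii).

The groups in Table~\ref{table:EH} have Weyl group $B_2$, so nonorthogonal walls belong to different conjugacy classes, and (i) is read off from the table. The fixed vectors are the same as for the full isotropy group, so (ii) follows from the first case.
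\end{proof}

\begin{table}[h]
\centering
\begin{tabular}{lllll}
\toprule
Group & Module & Principal isotropy & \multicolumn{2}{l}{$V_\alpha$ for the two classes of walls}\\ \midrule
$\s{SO}_2\times\s{G}_2$ & $\R^2\otimes\R^7$ & $\mathbb{Z}_2\cdot\s{SU}_2$ & $\R$ & $\R_-\oplus\C^2$\\
$\s{SO}_2\times\s{Spin}_7$ & $\R^2\otimes\R^8$ & $\mathbb{Z}_2\cdot\s{SU}_3$ & $\R$ & $\C^3$\\
$\s{SU}_2\times\s{SU}_k$, $k\geq3$ & $\C^2\otimes\C^k$ & $\s{U}_1\times\s{SU}_{k-2}$ & $\C_2$ & $\R\oplus(\C_1\otimes\C^{k-2})$\\
$\s{SU}_5$ & $\Lambda^2\C^5$ & $\s{SU}_2\times\s{SU}_2$ & $\R^4$ & $\R\oplus\C^2$\\
$\s{Spin}_{10}$ & $\C^{16}$ & $\s{SU}_4$ & $\R^6$ & $\R\oplus\C^4$\\
\bottomrule
\end{tabular}
\bigskip
\caption{The remaining irreducible representations of cohomogeneity two. Here $\R_-$ is the sign character, and $\C_j$ has weight $j$.}
\label{table:EH}
\end{table}

\subsection{The structure of the sections}
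For $X\in\g{g}$, the component $X^\top$ of $X^*$ tangent to $\Sigma$ is a bounded Killing field of $\Sigma$, and these fields span every tangent space of $\Sigma$. The next result is proved in \cite[\S4]{Ly} for symmetric $M$. It is closely related to Nikolayevsky's description of homogeneous spaces with a totally geodesic hypersurface~\cite{Ni}.

\begin{proposition}\label{prop:section}
There are decompositions $\Sigma=F_0\times F_1\times\dots\times F_r$ and $W=W_1\times\dots\times W_r$, where $F_0$ is compact and $W_i\neq\{1\}$ acts only on $F_i$. For $i\geq1$, either $F_i$ is a round sphere of dimension at least two, or it is a Euclidean space and $W_i$ is an irreducible affine Weyl group. Each $X^\top$ is a sum of Killing fields of the factors, which are parallel on the Euclidean factors.
\end{proposition}

\begin{proof}
Killing fields split along the de Rham decomposition of $\Sigma$, and each reflection acts on a single de Rham factor. On the Euclidean factor, bounded Killing fields are parallel and $W$ acts cocompactly, so this factor splits as claimed. Let $F_0$ be the product of the factors on which $W$ acts trivially. It remains to show that a nonflat irreducible factor $F$ admitting a reflection is a round sphere.

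The manifold $F$ is homogeneous and simply connected, so the isotropy groups of $\Isom^0(F)$ are connected. Let $u\in T_pF$ be a unit normal of the mirror, and let $D$ be the span of its orbit under the isotropy group. The reflections in the vectors of this orbit generate a dense subgroup of $\s{O}(D)$. Indeed, if $\dim D>1$ they generate an infinite irreducible group, because the orbit is connected, and \cite{EP} applies. Hence $\s{O}(D)\times\{\id_{D^\perp}\}$ consists of differentials of isometries, and $D$ extends to a distribution invariant under these isometries and under $\Isom^0(F)$.

By $\s{O}(D)$-invariance, $D^\perp$ is autoparallel, and $(\nabla_ab)_{D^\perp}=\langle a,b\rangle\eta$ for sections $a,b$ of $D$, where $\eta$ is an invariant vector field. A Killing field $X$ preserves $D^\perp$, so its component $X_D$ satisfies $[X_D,\eta]\in D^\perp$. Therefore
\[
\eta|X_D|^2=2\langle\nabla_{X_D}\eta,X_D\rangle=-2|\eta|^2|X_D|^2 .
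\]
Taking $X$ bounded with $X_D\neq0$, we get $\eta=0$. Thus $D$ is parallel, $D=TF$, and $F$ has constant curvature. The curvature is positive, since hyperbolic space has no nonzero bounded Killing fields.
\end{proof}

We call $F_0,\dots,F_r$ the \emph{factors}. Given a factor $F$, we write $\Sigma=F\times F'$ and denote its reflection group by $W_F$. By Proposition~\ref{prop:section}, the moment of a vector $v$ tangent to $F$ at $(x,y)$ does not depend on $y$. If $F=\R^k$, it is a linear function of $v\in\R^k$ alone. If $F=\Sph^n$, which we rescale to be the unit sphere, there is a linear map $\mu\colon\Lambda^2\R^{n+1}\to\g{g}$ such that
\begin{equation}\label{eq:linear}
\mu(v)=\mu(x\wedge v),\qquad \langle\nabla_vX^*,w\rangle=Q(\mu(v\wedge w),X)\qquad\text{for } v,w\in T_x\Sph^n .
\end{equation}

\section{The fibration associated with a factor}\label{sec:fibration}

Fix a factor $F$. In this section, sums over $\alpha$ run over the walls of $W_F$. Our first lemma is modeled on Wilking's splitting of Jacobi fields in nonnegative curvature~\cite{Wi}. The boundedness of Killing fields replaces the curvature assumption.

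\begin{lemma}\label{lem:key}
Let $\xi$ be the moment of a geodesic $\gamma$ of $\Sigma$ that is tangent to $F$ and passes through a regular point. Then $\g{h}=\g{c}(\xi)+\sum_\alpha\g{h}_\alpha$.
\end{lemma}

\begin{proof}
Let $X\in\g{g}$ be such that the linear form $\theta(Y)=-Q(X,[Y,\xi])$ on $\g{h}$ vanishes on every $\g{h}_\alpha$. We must show that $\theta=0$. Note that $\theta(\g{h}_0)=0$. At regular times $t$, the component of $X^*$ normal to $\Sigma$ equals $\varphi(t)^*_{\gamma(t)}$ for a unique $\varphi(t)\in\g{h}\cap\g{h}_0^\perp$. Since $\omega$ vanishes on $\g{h}\times\g{h}$, equation \eqref{eq:omega} yields
\begin{equation}\label{eq:theta}
\theta(Y)=\langle\varphi'(t)^*,Y^*\rangle_{\gamma(t)},\qquad Y\in\g{h}.
\end{equation}
Hence $f=\theta\circ\varphi$ satisfies $f'=|\varphi'(t)^*|^2\geq c\,|\theta|^2$ for some constant $c>0$.

Singular times are isolated. Let $t_0$ be one, and choose a basis $Y_j$ of $\g{h}\cap\g{h}_0^\perp$ whose first $k$ elements span $\g{h}_{\gamma(t_0)}\cap\g{h}_0^\perp$. As $\gamma'(t_0)$ is regular for the slice representation, the fields
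\begin{equation}\label{eq:frame}
(t-t_0)^{-1}Y_j^*\quad(j\leq k),\qquad Y_j^*\quad(j>k)
\end{equation}
form a smooth frame of the normal bundle of $\Sigma$ along $\gamma$ near $t_0$. So the coefficients of $\varphi$ with $j>k$ extend smoothly to $t_0$. By \eqref{eq:slice}, $\theta(Y_j)=0$ for $j\leq k$. Thus $f$ is smooth on $\R$, and tends to infinity if $\theta\neq0$.

On the other hand, $\gamma$ returns at arbitrarily large times to a fixed compact subset of the regular part of $M$. This is clear for $F_0$ and for spheres, and follows from the recurrence of linear flows on tori if $F$ is Euclidean. At those times $\varphi$ is bounded. Hence $\theta=0$.
\end{proof}

Let $\rho_F\colon M\to F/W_F$ be the natural map. Let $L\supset K$ be the identity component of the closed subgroup
\[
\{l\in G:\rho_F(gl\cdot o)=\rho_F(g\cdot o)\text{ for all }g\in G\}.
\]
Then $N=G/L$ is simply connected, and $\rho_F$ factors through the projection $\pi_F\colon M\to N$. Define the $G$-invariant family of cones
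\[
\cC=\{g\cdot v: g\in G,\ v\in T\Sigma\text{ tangent to }F\},\qquad \cC_p=\cC\cap T_pM,
\]
and put $\cD_p=\operatorname{span}\cC_p$. A vector $X\in\g{g}$ belongs to $\g{l}$ exactly when $g\cdot X_o^*$ is tangent to the fiber of $\rho_F$ whenever $g\cdot o$ is regular, that is, when $X_o^*\perp\cC_o$. So $\cD$ is the orthogonal complement of the fibers of $\pi_F$.

We say that $F$ is \emph{linear} if $\cC_p$ has nonempty interior in $\cD_p$. This does not depend on $p$.

\begin{lemma}\label{lem:dim}
Let $F$ be $F_0$ or a sphere, and put $d=\dim F+\sum_\alpha m_\alpha$.
\begin{enumerate}[\rm(i)]
\item If $\cC_p$ contains a nonempty open subset of a $d$-dimensional subspace $T$, then $\cD_p=T$. In particular, $F$ is linear.
\item If $F$ is linear, then $\cD$ is orthogonal to the cone of any other factor.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $(g,v)\in G\times(TF\times F')$ with $g\cdot v\in T_pM$ form a principal $G_p$-bundle over $TF\times F'$, hence a connected analytic manifold. The analytic map $\Psi(g,v)=g\cdot v$ has image $\cC_p$. If $v\neq0$ is based at a regular point $x$, we claim that
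\begin{equation}\label{eq:conormal}
\operatorname{im}d\Psi_{(g,v)}\perp g\cdot\bigl(\g{c}(\mu(v))^*_x\oplus T_xF'\bigr).
\end{equation}
We may assume that $g=e$. A vector in the image is $J'(0)$ for a Jacobi field $J=X^*+J_1$ with $J(0)=0$, where $X\in\g{g}$ and $J_1$ is tangent to $\Sigma$ with parallel $F'$-component. The $F'$-component of $X^\top$ is also parallel along the geodesic, so $J'(0)\perp T_xF'$. For $Y\in\g{c}(\mu(v))$ we have $\langle J'(0),Y^*\rangle=\omega(J,Y^*)=0$ by \eqref{eq:omega}. This proves \eqref{eq:conormal}. By Lemma~\ref{lem:key}, the rank of $\Psi$ is therefore at most $d$.

In case (i), Sard's theorem, applied to $\Psi$ followed by the projection onto $T$, shows that almost every point of the given open set is the image of a point of rank $d$. The points of rank $d$ are covered by countably many open sets, each mapped onto a connected analytic $d$-dimensional submanifold. One of these submanifolds meets $T$ in a set of positive measure, and so lies in $T$. By analyticity, $\cC_p\subset T$.

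In case (ii), the image of $d\Psi$ is $\cD_p$ on a dense set, and the assertion follows from \eqref{eq:conormal} by continuity.
\end{proof}

\begin{proposition}\label{prop:base}
Let $F$ be $F_0$ or a sphere, and suppose that $F$ is linear. Then $\pi_F$ is a Riemannian submersion for a $G$-invariant metric on $N$. If $F=F_0$, then $H$ acts trivially on $N$. If $F$ is a sphere, then $N$ is a compact rank one symmetric space on which $H$ acts polarly.
\end{proposition}

\begin{proof}
Let $\pi_F(p)=\pi_F(p')$. Pulling back covectors to $p$ and to $p'$ gives two quadratic forms on $T^*_{\pi_F(p)}N\cong\cD_p$. Take $g\in G$ with $g\cdot p$ and $g\cdot p'$ regular, and a smooth function $f$ on the regular part of $F/W_F$. The function $f\circ\rho_F\circ g$ descends to $N$. At both $p$ and $p'$, its gradient has the length of $\nabla f$ at $\rho_F(g\cdot p)$. Such gradients are dense in $\cC_p$, which has nonempty interior. So the two forms agree, and the metric descends to $N$.

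By Lemma~\ref{lem:dim}(ii), $F'$ is tangent to the fibers of $\pi_F$, while $F$ is horizontal. So $F$ projects to a section of the $H$-action on $N$. If $F=F_0$, then $\dim N=\dim F_0$ by Lemma~\ref{lem:dim}(i), and the action is trivial.

If $F$ is the unit sphere, the unit vectors of $\cC$ generate $2\pi$-periodic horizontal geodesics. Thus a nonempty open set of unit vectors of $N$ generate $2\pi$-periodic geodesics, and by analyticity all of them do. A simply connected Riemannian homogeneous space whose geodesics are all closed with a common period is isometric to a compact rank one symmetric space \cite[Theorem~7.55]{Besse}.
\end{proof}

We call $F$ \emph{essential} if it is Euclidean, or if it is a sphere on which $W_F$ has no fixed point. Then $W_F$ has no nonzero invariant vector in $\R^k$, respectively in $\Lambda^2\R^{n+1}$. For the latter, note that the reflection $s_u$ in a unit vector $u$ satisfies
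\begin{equation}\label{eq:refl}
\zeta-s_u\zeta=2\,u\wedge\iota_u\zeta,\qquad\zeta\in\Lambda^2\R^{n+1}.
\end{equation}
For any factor, let $\g{z}_F$ be the span of the vectors $\Ad_h\mu(v)$ with $h\in H$ and $v$ tangent to $F$. Let $\hat H\supset H$ be the identity component of $\{g\in G:\rho_F\circ g=\rho_F\}$. Its Lie algebra is $\g{z}_F^\perp$.

\begin{lemma}\label{lem:reduction}
Let $F$ be essential. Then $\g{z}_F$ is orthogonal to the $H$-fixed vectors of $\g{g}$ and to the corresponding space of any other factor. The group $\hat H$ acts polarly, with $(F,W_F)$ in the role of $(\Sigma,W)$, and gives rise to the same $\cC$ and $N$.
\end{lemma}

\begin{proof}
Let $H_F$ be the closure of the group generated by the $H_\alpha^0$, and let $\xi$ be as in Lemma~\ref{lem:key}. By that lemma the compact orbit $\Ad(H_F)\xi$ is open in $\Ad(H)\xi$, so the two coincide. Hence, if $X\in\g{g}$ is fixed by $H_F$, then $Q(\Ad_h\xi,X)=Q(\xi,X)$ for all $h\in H$. The linear form $Q(\mu(\cdot),X)$ on $\R^k$ or $\Lambda^2\R^{n+1}$ is thus $W_F$-invariant, hence zero, and $X\perp\g{z}_F$. This applies to $X=\mu(v')$ for $v'$ tangent to $F'$, because $v'$ can be moved to any wall of $W_F$ without changing its moment. The first assertion follows.

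At a regular point $x\in\Sigma$, the normal space of $\hat H\cdot x$ consists of the vectors of $T_x\Sigma$ with moment in $\g{z}_F$, so it equals $T_xF$. The copy of $F$ through $x$ therefore meets all $\hat H$-orbits, and it is everywhere orthogonal to them. Since $\hat H$ contains $H$ and preserves $\rho_F$, its orbits are the fibers of $\rho_F$. Finally, $\cC$ is the set of $G$-translates of the vectors normal to the $\hat H$-orbits.
\end{proof}

\section{Euclidean factors}\label{sec:flat}

We will use the following theorem of Kollross \cite[Theorem~A]{Ko17}: an indecomposable hyperpolar action of cohomogeneity greater than one on a symmetric space of compact type is orbit equivalent to a Hermann action.

\begin{proposition}\label{prop:flat}
Let $F=\R^k$ be a Euclidean factor. The ideal of $\g{g}$ generated by $\g{z}_F$ is semisimple, and $\hat H$ acts on $N$ with cohomogeneity $k$. If $k\geq2$, then $N$ with the metric induced by $Q$ is a symmetric space of compact type, and the $\hat H$-action on it is a Hermann action.
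\end{proposition}

\begin{proof}
Call this ideal $\g{g}_1$. By Lemma~\ref{lem:reduction} it is orthogonal to the center, and $N/\hat H=\R^k/W_F$. The ideal $\g{g}_1^\perp$ is the largest one contained in $\hat{\g{h}}=\g{z}_F^\perp$, and also the largest one contained in $\g{l}=\mu(\cC_o)^\perp$. Let $G_1$ be the simply connected group with Lie algebra $\g{g}_1$, endowed with the bi-invariant metric $Q$. Let $H_1$ and $L_1$ be its connected subgroups with Lie algebras $\g{h}_1=\hat{\g{h}}\cap\g{g}_1$ and $\g{l}_1=\g{l}\cap\g{g}_1$. Then $N=G_1/L_1$, and the two-sided action of $H_1\times L_1$ on $G_1$ has orbit space $\R^k/W_F$.

Pull back the linear coordinates of an open alcove to $G_1$. At a point $g$ with $g\cdot o=h\cdot x$, where $h\in H_1$ and $x$ is in the alcove, their gradients are the right translates of the vectors $\Ad_h\mu(e_i)$. These have constant inner products, so the quotient metric is flat. By O'Neill's formula, the horizontal planes of $G_1$ have zero curvature. Thus $\g{a}=\mu(\R^k)$ is abelian, and the action on $G_1$ is hyperpolar, with section $\Exp(\g{a})g$ for $g\cdot o=x$. This action is indecomposable. Indeed, its orbit space is a simplex, so one of the two actions in a product decomposition would be transitive, whereas $\g{a}$ lies in no proper ideal of $\g{g}_1$.

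Let $k\geq2$. By the theorem of Kollross, $H_1\times L_1$ has the same orbits as a group whose Lie algebra $\g{u}$ is a symmetric subalgebra of $\g{g}_1\oplus\g{g}_1$. Let $(X,X')\in\g{u}$. If the right translate of $\xi$ is normal to the orbit at $g$, then
\[
Q(X,\xi)=Q(X',\Ad_g^{-1}\xi).
\]
Replacing $(g,\xi)$ by $(hg,\Ad_h\xi)$ with $h\in H_1$ does not change the right-hand side. The average of the left-hand side over $h$ is zero, because $\xi\in\g{z}_F$ and $\g{z}_F$ has no nonzero fixed vectors. So both sides vanish, which means that $\g{u}\subset\g{h}_1\oplus\g{l}_1$.

The complement $\g{u}^\perp$ is a sum of pairwise inequivalent irreducible $\g{u}$-modules, each of which generates an ideal as a subalgebra. Since $\g{h}_1\oplus\g{l}_1$ contains no nonzero ideal, it equals $\g{u}$. The involution defining $\g{u}$ is the orthogonal reflection in $\g{u}$, so it preserves both copies of $\g{g}_1$. Hence $(\g{g}_1,\g{h}_1)$ and $(\g{g}_1,\g{l}_1)$ are symmetric pairs.
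\end{proof}

\section{Spherical factors}\label{sec:sphere}

The aim of this section is to prove the following result.

\begin{theorem}\label{th:linear}
The factor $F_0$ and all spherical factors are linear.
\end{theorem}

Suppose first that $W_F$ fixes a point $x\in F$, as it does for $F=F_0$. Let $p=(x,y)$, where $y\in F'$ lies on no wall. The group $H_p$ fixes $T_pF'$ pointwise, so $H_p\cdot T_pF$ is the orthogonal complement of $T_pF'$ in $\nu_p$. This subspace lies in $\cC_p$ and has dimension $d$ by \eqref{eq:slice}. Lemma~\ref{lem:dim}(i) shows that $F$ is linear.

Otherwise $F$ is essential. By Lemma~\ref{lem:reduction} we may then assume, for the rest of the section, that $\Sigma=\Sph^n$ with $n\geq2$ and that $W$ has no fixed point. We now label each wall by a unit normal $\alpha\in\R^{n+1}$, called a \emph{root}. Put $\g{s}=\mu(\Lambda^2\R^{n+1})$. We call the action \emph{untwisted} if $[\g{h},\g{s}]\perp\g{s}$, and \emph{twisted} otherwise.

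\subsection{The untwisted case}
We show that $\cC_p\setminus\{0\}$ is a submanifold with constant Gauss map.

\smallskip\noindent\emph{Step 1: centralizers.}
Call a decomposable bivector $\zeta\neq0$ \emph{generic} if $\dim\g{c}(\mu(\zeta))$ is minimal and its great circle meets no intersection of two walls. Along a curve of generic bivectors, with moments $\xi(t)$, let $Y(t)\in\g{c}(\xi(t))$ be smooth. Then $[Y,\xi']=-[Y',\xi]$, and so
\[
Q([Y,\xi'],[Y,\xi'])=Q(\xi',[Y,[Y',\xi]])=Q(\xi',[[Y,Y'],\xi])=0 .
\]
Thus $Y'\in\g{c}(\xi)$, and $\g{c}(\mu(\zeta))$ is locally constant. An open set of decomposable bivectors spans $\Lambda^2\R^{n+1}$. Hence, for generic $\zeta$, $\g{c}(\mu(\zeta))$ is the centralizer $\g{c}$ of $\g{s}$ in $\g{h}$.

\smallskip\noindent\emph{Step 2: rotations of the section.}
The kernel of $\mu$ in $\Lambda^2\R^{n+1}$ is $W$-invariant and contains no nonzero decomposable bivector, so it is zero by \eqref{eq:refl}. Consequently $X\mapsto X^\top$ is a linear isomorphism $\g{s}\to\g{so}_{n+1}$. For $X\in\g{s}$, the form $\theta$ in \eqref{eq:theta} vanishes along every geodesic of $\Sigma$, so $\varphi$ is locally constant on the regular part. By analyticity, $X=\tilde X+Z$ with $Z\in\g{h}$ and $\tilde X^*$ everywhere tangent to $\Sigma$. Therefore every rotation of $\Sigma$ is induced by an element of $G$. In particular $\cC_p\setminus\{0\}$ is an orbit of $\R_{>0}\times G_p$, and hence a connected submanifold. Let $\Gamma(v)=T_v\cC_p$ be its Gauss map.

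Fix orthonormal $x,v\in\R^{n+1}$ with $x$ regular and $x\wedge v$ generic. Decompose $\xi=\mu(x\wedge v)=\tilde X+Z$ as above, and let $g_t=\Exp(t\tilde X)$. Since $\Ad_{g_t}$ preserves $\g{s}$, we have $[\tilde X,\xi]=-[Z,\xi]\in\g{s}\cap\g{s}^\perp=0$. So $g_t$ fixes $x\wedge v$, and moves $x$ along the corresponding great circle with speed $Q(\tilde X,\xi)=Q(\xi,\xi)>0$.

\smallskip\noindent\emph{Step 3: the tangent space of the cone.}
The linear spaces $E_t=g_t^{-1}\cdot\nu_{g_t\cdot x}$ lie in $\cC_x$ and contain $v$. We claim that
\begin{equation}\label{eq:span}
\Gamma(v)=\sum_{t\in\R}E_t=(\g{c}^*_x)^\perp .
\end{equation}
We have $\sum E_t\subset\Gamma(v)\subset(\g{c}_x^*)^\perp$ by \eqref{eq:conormal}. So let $w\in T_xM$ be orthogonal to all $E_t$; we must show that $w\in\g{c}_x^*$.

The vector $g_t\cdot w$ is tangent to the $H$-orbit for every $t$, including the singular times. Expanding it in the frames \eqref{eq:frame}, we see that $g_t\cdot w=Y_w(t)^*_{g_t\cdot x}$ for a unique smooth curve $Y_w$ in $\g{h}\cap\g{h}_0^\perp$, which depends linearly on $w$. If $t_1$ is the period of $g_t\cdot x$, then $g_{t_1}$ acts isometrically on the space of all such $w$, and $Y_w(t+t_1)=Y_{g_{t_1}\cdot w}(t)$. Hence $Y_w$ is bounded.

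Put $D=\ad_\xi$ and $A(t)=\Ad_{\Exp(tZ)}Y_w(t)\in\g{h}$. The curve $B(t)=e^{-tD}A(t)=\Ad_{g_t}^{-1}Y_w(t)$ satisfies $B(t)_x^*=w$, so $B',B''\in\g{g}_x$. As $\xi$ is orthogonal to the subalgebras $\g{g}_x$ and $\g{h}$, we get $Q(DB',B'')=0$ and $Q(DA',A'')=0$. With $a=DA'$ and $b=D^2A$, the first equation reads $Q(a-b,A''-2a+b)=0$. Combined with the second, it gives
\[
\tfrac12\,Q(DA,DA)''=3Q(a,a)-3Q(a,b)+Q(b,b).
\]
The right-hand side is positive definite in $(a,b)$. So $Q(DA,DA)$ is convex and bounded, hence constant, and $b=0$. Since $D$ is skew-symmetric, $DA=0$. Thus $Y_w(0)\in\g{c}(\xi)=\g{c}$, which proves \eqref{eq:span}.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{eq:span} and continuity, $\Gamma$ is constant on $T_x\Sigma\setminus\{0\}$. By Step~2, it is constant on $T_p\Sigma\setminus\{0\}$ for every $p\in\Sigma$. Suppose that $p$ lies on exactly one wall $\alpha$. Since $n\geq2$, the group $H_\alpha$ fixes a nonzero vector of $T_p\Sigma$, and therefore preserves the constant value of $\Gamma$. So $\Gamma$ is constant on $\nu_p\setminus\{0\}=H_\alpha\cdot(T_p\Sigma\setminus\{0\})$.

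It follows that $\Gamma$ is constant on each $E_t\setminus\{0\}$, and \eqref{eq:span} gives $d\Gamma_v=0$. By homogeneity $\Gamma$ is constant. The cone $\cC_x\setminus\{0\}$ is thus open in a linear subspace, and $F$ is linear.

\subsection{The twisted case}
A root is \emph{isolated} if it is orthogonal to all roots not proportional to it. We first find an isolated root $\delta$ with $m_\delta=1$, and then deduce linearity from its existence.

The group $H_\alpha$ fixes $\mu(\Lambda^2\alpha^\perp)$ pointwise. So, by Lemma~\ref{lem:key} and linearity, twistedness implies that for some root $\alpha$ the alternating form
\[
c\colon\alpha^\perp\times\alpha^\perp\to V_\alpha^*,\qquad c(u,u')(Y)=Q([Y,\mu(u\wedge\alpha)],\mu(u'\wedge\alpha)),
\]
is nonzero. Fix such an $\alpha$. The values of $c$ are fixed by $H_0$, and $c$ is equivariant under the elements of $H$ that induce reflections $s_\beta$ with $\beta\perp\alpha$. Let $S$ be the orthogonal complement of $\ker c$ in $\alpha^\perp$. Then $\dim S\geq2$.

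\begin{lemma}\label{lem:support}
The space $S$ is a sum of irreducible $W$-submodules of $\R^{n+1}$.
\end{lemma}

\begin{proof}
For every root $\alpha'$ conjugate to $\alpha$, the module $V_{\alpha'}$ has a trivial summand. Any two walls of $\Sph^n$ meet, so by Lemma~\ref{lem:rank2}(i) these roots are mutually orthogonal, up to sign. They form a basis $\alpha=e_1,e_2,\dots,e_k$ of the irreducible submodule containing $\alpha$. If $k\geq2$, then $W$ acts on it as the group $B_k$ of all signed permutations. For $j\geq2$ and $u\perp\alpha,e_j$, Lemma~\ref{lem:rank2}(ii) and equivariance under $s_{e_j}$ give $c(e_j,u)=-c(e_j,u)$. So $e_j\in\ker c$, and $S$ lies in the sum of the other irreducible submodules. It is invariant under their reflections, which proves the lemma.
\end{proof}

At a point $u$ of the wall of $\alpha$, let $U\cong U_\alpha$ be the span of $H_\alpha\cdot\alpha$ in $T_uM$. Parallel transport along the wall identifies these spaces, $H_\alpha$-equivariantly and preserving $\alpha$. The algebra $\mathbb{D}$ of $H_\alpha$-endomorphisms of $U$ is $\R$, $\C$ or $\mathbb{H}$, and $\Img\mathbb{D}$ consists of its skew-symmetric elements.

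\begin{lemma}\label{lem:clifford}
For each root $\beta\in S$ there are a complex structure $J_\beta\in\Img\mathbb{D}$ and an $H_\alpha$-submodule $\cV_\beta\subset\g{so}(U)$ with the following properties: $\cV_\beta\cong V_\beta$ as $H_0$-modules, and every element of $\cV_\beta$ is a multiple of a complex structure that anticommutes with $J_\beta$.
\end{lemma}

\begin{proof}
Let $E(a,u)$ be the moment of $a\in U$ at the point $u$. It is linear in $a$, and $E(h\cdot\alpha,u)=\Ad_h\mu(u\wedge\alpha)$ for $h\in H_\alpha$. So $E$ extends to an equivariant bilinear map $U\times\alpha^\perp\to\g{g}$. Define $C(u,u')\in\mathbb{D}$ by
\[
\langle C(u,u')a,a'\rangle=Q(E(a,u),E(a',u')).
\]
Then $c(u,u')(Y)=\langle C(u,u')(Y\cdot\alpha),\alpha\rangle$. By Lemma~\ref{lem:support}, $\alpha$ and $\beta$ lie in different irreducible submodules. We can thus choose a point $p$ on the walls of $\alpha$ and $\beta$, and on no other, with $c(\beta,p)\neq0$. In particular $C(\beta,p)\neq0$.

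The spaces $U$ and $U_\beta$ are $H_p$-submodules of $\nu_p$. Define an $H_p$-equivariant linear map $\tau\colon U_\beta\to\operatorname{End}(U)$ by
\[
\langle\tau(b)a,a'\rangle=\langle\nabla_b\,\mu(a')^*,a\rangle_p .
\]
The endomorphism $\tau(\beta)$ commutes with $H_\alpha$, and \eqref{eq:linear} gives $\tau(\beta)\alpha=C(\beta,p)\alpha$. Hence $\tau(\beta)=C(\beta,p)$. The invariant linear form $\tr\circ\,\tau$ on $U_\beta$ vanishes, so $\tau(\beta)\in\Img\mathbb{D}$. After rescaling $\tau$, we may assume that $J_\beta=\tau(\beta)$ is a complex structure. As $H_p$ is transitive on the unit sphere of $U_\beta$, every $\tau(b)$ is skew-symmetric with $\tau(b)^2=-|b|^2\id$. Let $\cV_\beta$ be the image of the orthogonal complement of $\beta$ in $U_\beta$.
\end{proof}

\begin{lemma}\label{lem:isolated}
There is an isolated root $\delta$ with $m_\delta=1$.
\end{lemma}

\begin{proof}
Let $\beta\in S$ be a root. By Lemma~\ref{lem:clifford}, $\dim U=4k$ for some $k$, and evaluation at $\alpha$ embeds $\cV_\beta$ into $\{\alpha,J_\beta\alpha\}^\perp$ as an $H_0$-module. So $m_\beta\leq4k-2$. The image $P$ of $H_\alpha^0$ in $\s{SO}(U)$ is transitive on the unit sphere and commutes with $J_\beta$. The classification of transitive actions on spheres \cite[7.13]{Einstein} leaves two possibilities.
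\begin{itemize}
\item $P=\s{SU}_{2k}$ or $\s{U}_{2k}$, with $k\geq2$. Then $J_\beta$ is independent of $\beta$, up to sign. The skew-symmetric maps anticommuting with it form the module $\Lambda^2\C^{2k}$. This is irreducible over $\R$, except for $P=\s{SU}_4$, where it is $\R^6\oplus\R^6$. Hence $P=\s{SU}_4$, $m_\beta=6$ and $\cV_\beta\alpha=\{\alpha,J_\beta\alpha\}^\perp$.
\item $P=\s{Sp}_k$ or $\s{Sp}_k\s{U}_1$. Let $\g{q}\cong\Img\mathbb{H}$ be the centralizer of $\s{Sp}_k$ in $\g{so}(U)$, and let $\Pi_\beta$ be the plane orthogonal to $J_\beta$ in $\g{q}$. The skew-symmetric maps anticommuting with $J_\beta$ form the module $\Pi_\beta\oplus(\Lambda\otimes\Pi_\beta)$, where $\Lambda$ is the irreducible module of traceless quaternionic Hermitian matrices, of dimension $(k-1)(2k+1)$. Hence either $\cV_\beta\subset\Pi_\beta$, or $P=\s{Sp}_2$ and $m_\beta\in\{5,6\}$. In both cases $\cV_\beta\alpha\cap\Pi_\beta\alpha\neq0$, in the second by counting dimensions.
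\end{itemize}
In the second item, $H_0$ acts on $\g{q}$ by rotations that fix $\Img\mathbb{D}$ pointwise. Either this action is trivial, or all planes $\Pi_\beta$ coincide and $H_0$ rotates them. So the irreducible $H_0$-submodules of the various $\Pi_\beta$ are all isomorphic.

In every case, then, the modules $V_\beta$ with $\beta\in S$ have a common summand. By Lemmas~\ref{lem:rank2}(i) and~\ref{lem:support}, all roots in $S$ are isolated.

Take two orthogonal roots $\beta,\delta\in S$, and suppose that $m_\beta\geq m_\delta\geq2$. Let $q$ lie on their walls and on no other. The image $R$ of $H_q^0$ in $\s{SO}(U_\beta)\times\s{SO}(U_\delta)$ is transitive on $\Sph^{m_\beta}\times\Sph^{m_\delta}$. Its isotropy group $R_0$ is connected, and is the image of $H_0^0$ acting on $V_\beta\oplus V_\delta\cong\cV_\beta\oplus\cV_\delta$. So $R_0$ is a quotient of the stabilizer of $\alpha$ in $P$.

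If $m_\beta=2$, then $R=\s{SO}_3\times\s{SO}_3$ and $\dim R_0=2$. This is impossible, since $H_0^0$ acts on $\g{q}$ through at most a circle. Hence $m_\beta\in\{5,6\}$, and $R_0$ is a quotient of $\s{SU}_3$ or $\s{Sp}_1$. If $m_\delta=2$, then $R_0$ would act on $V_\delta$ as $\s{SO}_2$, so $m_\delta\in\{5,6\}$ as well. The product of the two spheres is now $4$-connected. Thus $\pi_1(R)$ is finite and $\pi_3(R)\cong\pi_3(R_0)$, so $R$ is simple and $\dim R_0\in\{3,8\}$. The simple groups transitive on $\Sph^5$ have dimension $8$ or $15$, and those transitive on $\Sph^6$ have dimension $14$ or $21$. Hence $m_\beta=m_\delta$, and $\dim R=2m_\beta+\dim R_0$ is $13$ or $18$ for $m_\beta=5$, and $15$ or $20$ for $m_\beta=6$. This is a contradiction.
\end{proof}

We can now finish the proof of Theorem~\ref{th:linear}. Let $p=\delta\in\Sph^n$, with $\delta$ as in Lemma~\ref{lem:isolated}. All walls but that of $\delta$ pass through $p$. So $\nu_p\subset\cC_p$ has dimension $d-1$, and contains no nonzero $H_p^0$-fixed vector.

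Write $\g{h}_\delta=\g{h}_0\oplus\R Y$. For any other wall $\beta$, the sum $\g{h}_\beta+\g{h}_\delta$ is an isotropy algebra by \eqref{eq:slice}. Therefore $\g{h}_p+\R Y$ is a subalgebra of the compact Lie algebra $\g{h}$. After changing $Y$ by an element of $\g{h}_p$, we may assume that $[\g{h}_p,Y]=0$. By Lemma~\ref{lem:key} and $H_p^0$-invariance,
\begin{equation}\label{eq:codim1}
\g{h}=\g{c}(\mu(v))+\g{h}_p+\R Y\qquad\text{for $v$ in a dense subset of }\nu_p .
\end{equation}

For $X\in\g{g}_p$ and $v\in\nu_p$, let $b_X(v)$ be the component of $X\cdot v$ tangent to $H\cdot p$, and put $\ell_X(v)=\langle X\cdot v,Y^*\rangle$. Since $\mu(X\cdot v)=[X,\mu(v)]$ is orthogonal to $\g{c}(\mu(v))$, for $v$ as in \eqref{eq:codim1} the condition $\ell_X(v)=0$ implies $b_X(v)=0$. Applying this to $\ell_{X'}(v)X-\ell_X(v)X'$, we obtain
\begin{equation}\label{eq:lb}
\ell_{X'}(v)\,b_X(v)=\ell_X(v)\,b_{X'}(v)\qquad\text{for all }X,X'\in\g{g}_p,\ v\in\nu_p .
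\end{equation}
The forms $\ell_X$ make up an $H_p^0$-submodule $\mathcal{L}$ of $\nu_p^*$. So either $\dim\mathcal{L}\geq2$ or $\mathcal{L}=0$.

Suppose that $\dim\mathcal{L}\geq2$. Then \eqref{eq:lb} shows that $b_X(v)=\ell_X(v)\lambda$ for a fixed nonzero vector $\lambda\perp\nu_p$. Put $T=\nu_p\oplus\R\lambda$, so that $\g{g}_p\cdot\nu_p\subset T$. From $[X,X']\cdot v\in T$ we get
\[
\ell_{X'}(v)\,X\cdot\lambda\equiv\ell_X(v)\,X'\cdot\lambda\pmod T .
\]
Given $X$, we can choose $X'$ and $v$ with $\ell_X(v)=0\neq\ell_{X'}(v)$. Hence $T$ is $G_p$-invariant. The map $G_p\times\nu_p\to T$ is a submersion at $(e,v)$ whenever some $\ell_X(v)\neq0$. Thus $\cC_p$ contains an open subset of the $d$-dimensional space $T$, and $F$ is linear by Lemma~\ref{lem:dim}(i).

Suppose that $\mathcal{L}=0$. Then all $b_X$ vanish, and $T_p(H\cdot p)$ extends to a $G$-invariant distribution, of which $H\cdot p$ is a compact integral manifold. So $H\cdot p$ is a fiber of a homogeneous fibration $M\to N'$. The group $H$ fixes the image of $p$, and its representation on the cotangent space there is the adjoint action on $\mu(\nu_p)$. In this way $Y$ acts on $\nu_p$, commuting with $H_p^0$.

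The flow that $Y$ induces on $\nu_p/H_p^0=T_p\Sigma/W_p$ is generated by the linear vector field sending $v\in T_p\Sigma$ to the projection of $Y\cdot v$ onto $T_p\Sigma$. This map commutes with the reflection group $W_p$, which has no nonzero fixed vector, so it is a real scalar on each irreducible summand. The flow has bounded orbits, so these scalars vanish. By \eqref{eq:codim1}, $H$ and $H_p^0$ therefore have the same cohomogeneity $n$ on $\nu_p$. So $H$ has the same cohomogeneity on $N'$ as on $M$, and its generic orbits in $M$ are tangent to the fibers of $M\to N'$. Hence $\cC$ is orthogonal to these fibers, and $\cC_p=\nu_p$. This completes the proof of Theorem~\ref{th:linear}.\qed

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:A}]
For each factor $F_i$, let $\rho_i$, $\pi_i\colon M\to N_i$, $\cD^i$ and $\g{z}_i$ be the objects defined in Section~\ref{sec:fibration}. Put $\pi=(\pi_0,\dots,\pi_r)$. We claim that the spaces $\cD^i_o$ are linearly independent.

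If $F_i$ is $F_0$ or a sphere, then $\cD^i$ is orthogonal to all the others, by Theorem~\ref{th:linear} and Lemma~\ref{lem:dim}(ii). Let $F_i$ and $F_j$ be distinct Euclidean factors. By Lemma~\ref{lem:reduction}, $\g{z}_j$ lies in the subalgebra $\g{z}_i^\perp$, which normalizes $\g{z}_i$, and vice versa. Hence $[\g{z}_i,\g{z}_j]\subset\g{z}_i\cap\g{z}_j=0$. The subalgebra generated by $\g{z}_i$ is normalized by $\g{z}_i$ and $\g{z}_i^\perp$, so it is an ideal. It contains $\mu(\cD_o^i)$, and is semisimple by Proposition~\ref{prop:flat}. Commuting semisimple ideals are independent, and the claim follows.

Thus $\pi$ is a submersion, and by compactness a fibration onto $N_0\times\dots\times N_r$. The $H$-orbits in $M$ are the fibers of $(\rho_0,\dots,\rho_r)$, and $\rho_i=\bar\rho_i\circ\pi_i$ for a map $\bar\rho_i$ on $N_i$. So these orbits are the preimages of the products of fibers of the $\bar\rho_i$. Since $\pi$ is onto, projecting to $N_i$ shows that the fibers of $\bar\rho_i$ are the $H$-orbits in $N_i$. In particular, for a Euclidean factor, $H$ and $\hat H$ have the same orbits in $N_i$, and Proposition~\ref{prop:flat} gives (a) or (b). For the other factors, the assertions follow from Theorem~\ref{th:linear} and Proposition~\ref{prop:base}.
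\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
In case (i), each $N_i$ of positive dimension equals $M$. Hence there is exactly one such factor, and it is of type (b) or (c). In type (c), $\pi$ is an isometry. In type (b), the proof of Proposition~\ref{prop:flat} shows that $M$ is given by a symmetric pair, so every invariant metric is symmetric.

In case (ii), let $p$ be a fixed point. The fiber of $\pi$ through $p$ lies in $H\cdot p$, so $\pi$ is a diffeomorphism. The $H$-orbits in $T_pM=\bigoplus\cD^i_p$ are products of orbits in the summands. So the summands of types (a) and (b), which have no nonzero fixed vectors, have no irreducible submodule in common. Hence all the $\cD^i_p$ are mutually orthogonal.

For $N_i$ of type (a) or (b), $H$ has the same orbits in $T_{\pi_i(p)}N_i$ as the isotropy group of $G$ at $\pi_i(p)$. In type (a) it is transitive on the unit sphere. In type (b), taking $o=p$, the symmetric subalgebra $\g{h}_1$ lies in $\g{l}_1$, which contains no nonzero ideal, so $\g{h}_1=\g{l}_1$. The inner product of $\cD_p^i$ therefore defines a $G$-invariant metric on $N_i$, which is two-point homogeneous in type (a) and hence symmetric in both types. So $M$ is the Riemannian product of $N_0$ and symmetric spaces. Since $M$ is irreducible and the action is nontrivial, $N_0$ is a point.
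\end{proof}

\begin{remark}\label{rem:converse}
Conversely, let $M\to N$ be a homogeneous fibration such that the $H$-orbits in $M$ are the preimages of those in $N$. If the action on $N$ is as in Proposition~\ref{prop:flat}, then the moments of the normal vectors at a regular point form an abelian subspace. The action on $M$ is then hyperpolar for the normal homogeneous metric. If instead $M\to N$ is a Riemannian submersion and the action on $N$ is polar, then the action on $M$ is polar exactly when the O'Neill tensor vanishes on the horizontal lifts of the tangent spaces of the sections. For example, this holds for the Hopf fibration of a Berger sphere when the sections in $\C P^n$ are totally real; compare~\cite{DiS}.
\end{remark}

\begin{remark}
Compactness cannot be dropped. The metric $dt^2+e^{2t}(dx^2+dy^2)+e^{-4t}dz^2$ on $\R^4$ is homogeneous, irreducible and not symmetric. The rotations of the $(x,y)$-plane act polarly on it, with section $\{y=0\}$, and have fixed points.
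\end{remark}

\end{document}
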